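\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Twisted special cycles and the Hodge conjecture]{Twisted special cycles and the Hodge conjecture for cycles of small dimension on compact Shimura varieties}
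\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Shimura variety defined by a Hermitian form of signature $(p,q)$ at one real place and definite at the others, with $p\ge q\ge2$. We prove the Hodge and Tate conjectures for cycles of dimension $k<p-p/q$ on $X$. Generalized special cycles do not supply enough classes. The missing cycles lie on fixed loci of similitudes and on products of ball quotients. For a Hermitian form in $n$ variables with arbitrary signatures, we prove that $H_k(X)$ is the image of the cohomology of a CM abelian variety under algebraic correspondences whenever $2k<n$, and we extend this to all classical groups. Combined with the recent theorem on CM abelian varieties, this gives the generalized Hodge conjecture in these degrees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

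\subsection{Algebraic cycles on unitary Shimura varieties}
Let $E$ be a CM field with maximal totally real subfield $F$. Let $V$ be an anisotropic Hermitian space of dimension $n$ over $E$, and let $D$ be the symmetric space of $\SU(V)(F\otimes\R)$. For a torsion free congruence subgroup $\Gamma\subset\SU(V)(F)$, the quotient $X=\Gamma\backslash D$ is a smooth projective variety. We denote its dimension by $d$.

We call $V$ \emph{standard of signature $(p,q)$} if $F\neq\Q$, the signature at one real place $v_1$ is $(p,q)$, and $V$ is positive definite at the other real places. This is case A of Shi's paper \cite{Shi}. The variety $X$ then has dimension $pq$. It carries the special cycles of Kudla and Millson \cite{KM} and the generalized special cycles of \cite{Shi}. One would like to know whether the Hodge conjecture holds for $X$, and whether these cycles account for it. For $q=1$, Bergeron, Millson and Moeglin \cite{BMM} proved the Hodge conjecture outside the middle third of the degrees. Our first theorem concerns higher rank.

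\begin{theorem}\label{thmA}
Let $V$ be standard of signature $(p,q)$ with $p\ge q\ge 2$, and let
\[k<p-\frac pq .\]
Then the Hodge and Tate conjectures hold for cycles of dimension $k$ on $X$. That is, every Hodge class in $H^{2d-2k}(X,\Q)$ is algebraic, and for every prime $\ell$ so is every Tate class in $H^{2d-2k}(X_{\overline\Q},\Q_\ell(d-k))$.
\end{theorem}

\begin{corollary}\label{corA}
In the same range, every Hodge class in $H^{2k}(X,\Q)$ is motivated in the sense of \cite{Andre}, hence absolute Hodge. Numerical and homological equivalence coincide for cycles of codimension $k$.
\end{corollary}

Generalized special cycles, even capped with Chern classes, do not suffice for Theorem \ref{thmA}. They already miss some Hodge classes for $k=q$ (Proposition \ref{notenough}). We use in addition \emph{twisted special cycles}. These are fixed loci of similitudes whose multiplier need not be a norm from $E$.

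Our second theorem allows arbitrary signatures. We say that $H_k(X)$ is \emph{CM-dominated} if there are a complex CM abelian variety $A$ and finitely many algebraic correspondences $H^{j_i}(A,\Q)\to H^{2d-k}(X,\Q)$ whose images span the target.

\begin{theorem}\label{thmB}
The homology $H_k(X)$ is CM-dominated in each of the following cases.
\begin{enumerate}
\item $X$ is defined by an anisotropic Hermitian space of dimension $n>2k$, with any signatures at the real places.
\item $X=\Gamma\backslash D$, where $\Gamma$ is a torsion free congruence subgroup of a simply connected anisotropic $\Q$-group with Hermitian symmetric space $D$, and each $\Q$-simple factor is defined by a Hermitian or skew Hermitian form of rank at least $4k+5$ over a division algebra with involution.
\end{enumerate}
\end{theorem}

The preprint \cite{OAI} proves the Hodge conjecture and the generalized Hodge conjecture for all complex CM abelian varieties. We use it for the following corollary and nowhere else.

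\begin{corollary}\label{corB}
In the cases of Theorem \ref{thmB}, Grothendieck's generalized Hodge conjecture holds for $H^{2d-k}(X,\Q)$. If $k$ is even, so do the Hodge and Tate conjectures. In particular they hold for cycles of dimension less than $n/4$ on the variety of any anisotropic Hermitian space of dimension $n$.
\end{corollary}

\begin{remark}
We produce cycles of small dimension, not of small codimension. By Corollary \ref{corA}, the Hodge conjecture in codimension $k<p-p/q$ would follow from the Lefschetz standard conjecture, but we do not prove it. For $\mathrm{Sp}(2n,\R)$ and $\mathrm O^*(2n)$, which are cases B and C of \cite{Shi}, the degrees in Theorem \ref{thmB} contain only Chern classes. Finally, Theorems \ref{bmm} and \ref{liu} below, which we quote, rest on the endoscopic classification for unitary groups. Our results depend on that theory just as those of \cite{BMM} do.
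\end{remark}

\subsection{Related works}
For $q\ge2$, the paper \cite{BMM} studies the classes of ``special'' refined Hodge type and reduces them to special cycles and classes of bidegree $(q,q)$. The Lefschetz $(1,1)$ theorem deals with the latter only when $q=1$. We take from \cite{BMM} the existence of certain theta lifts, and Section \ref{secTheta} follows their approach to the Weil representation.

Venkataramana \cite{Ven} introduced the averaging over Hecke translates that we use throughout. Developing an idea of his, Bergeron \cite[Th\'eor\`eme 5]{Ber} restricted classes to a product of Picard modular surfaces, and so proved the Hodge conjecture for cycles of the single dimension $k=q$ when $p\geq 2q+1$. This is the closest earlier result to Theorem \ref{thmA} that we know of, and our use of products of ball quotients comes from it. Theorem \ref{thmA} extends it to all $k<p-p/q$, and it covers $k=q$ as soon as $p\ge q+2\ge5$.

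Ichino and Prasanna \cite{IP} construct Hodge classes on other Shimura varieties of higher rank by theta lifting, and raise the question of their algebraicity. The proof in \cite{OAI} uses theta one-forms on Picard modular surfaces, through a principle close to Lemma \ref{independence}. The generation of $H^2$ of a ball quotient by one-forms appears in \cite{ST}, where it is attributed to Bergeron.

\subsection{Sketch of the proof of the main theorems}
It is enough to show that each nonzero Hodge class $\alpha\in H^{2k}$ has a nonzero integral over some algebraic cycle. For $b\in F^\times$, Anderson's cocycle gives a space $\Theta(b)$ of holomorphic or antiholomorphic $q$-forms. By \cite{BMM} and an argument with Galois conjugation, $\alpha$ pairs nontrivially with a product of Chern classes, special cycles and one class in $\Theta(1)\wedge\Theta(-c)$, where $c$ is totally positive. If $c$ is a norm, this last class is a value of the Kudla--Millson theta series, hence algebraic. Otherwise the theta series lives on an anisotropic group and has no Fourier expansion.

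The main point is that a similitude with multiplier $c$ carries $\Theta(-1)$ to $\Theta(-c)$. The two spaces therefore agree on its fixed locus, and the class becomes algebraic there. It also becomes algebraic on ball quotients. Averaging over Hecke translates reduces the choice of a suitable product of such subvarieties to Schubert calculus.

For Theorem \ref{thmB} we restrict to a product of small ball quotients. We enlarge one factor at a time, until its cohomology in the relevant degree comes from the Albanese variety.

\subsection{Outline of the paper}
Section \ref{secTaut} describes the cohomology in low degree. Section \ref{secTheta} treats theta forms, and Section \ref{secTwist} constructs the twisted special cycles. Theorem \ref{thmA} is proved in Section \ref{secA} and Theorem \ref{thmB} in Section \ref{secB}.

\subsection{Notations and conventions}
Cohomology has complex coefficients unless stated otherwise. A complex class is called algebraic, or Hodge, if it is a linear combination of rational classes with that property. We write $c\gg0$ if $c\in F$ is totally positive, $N$ for the norm of $E/F$, and $\langle b_1,\dots,b_m\rangle$ for a diagonal Hermitian space. The variety of $q$-planes in $\C^n$ is $\Gr(q,n)$. Its cohomology consists of symmetric polynomials in the Chern roots $x_1,\dots,x_q$ of the dual tautological bundle. The Schur polynomials $s_\lambda$ with $\lambda_1\le n-q$ form a basis, and the others vanish. We put $e=x_1\cdots x_q$. This is the class of $\Gr(q,n-1)$, and $e\,s_\lambda=s_{\lambda+(1,\dots,1)}$.

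\part{Cohomology, theta forms and cycles}

\section{Tautological classes and special types}\label{secTaut}
In this section we recall the averaging principle and compute the products to which it will be applied.

\subsection{Averaging}
Let $G$ be a simply connected, $\Q$-simple, anisotropic group whose symmetric space $D=G(\R)/K$ is Hermitian and not a point. Let $\hat D$ be the compact dual. Put
\[\cH=\cH(G)=\varinjlim_\Gamma H^*(\Gamma\backslash D),\]
where $\Gamma$ runs over the congruence subgroups. By Matsushima's formula \cite{BW}, this is a semisimple admissible $G(\A_f)$-module. By strong approximation its submodules are its $G(\Q)$-stable subspaces.

The invariants form the ring $\cT$ of \emph{tautological classes}. They are the $G(\R)$-invariant forms, and $\cT\cong H^*(\hat D)$. They are polynomials in Chern classes of automorphic vector bundles, hence algebraic. Let $\eta\mapsto\eta^\circ$ be the equivariant projection onto $\cT$. It is $\cT$-linear. If a closed form is viewed as a function $\Gamma\backslash G(\R)\to\wedge^*\p^*$, the projection is given by its mean value. We put $\int_G\eta=\int_{\hat D}\eta^\circ$, which is a nonzero multiple of $\int_{\Gamma\backslash D}\eta$.

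By a \emph{Hermitian subgroup} we mean a semisimple $\Q$-subgroup $H\subset G$ together with an equivariant, holomorphic, totally geodesic embedding $D_H\subset D$ of its symmetric space. We write $\eta|_H$ for the pullback of $\eta$ to a sufficiently deep congruence quotient of $D_H$, and $\int_H$ for the integral over that quotient, normalized in the same way.

\begin{lemma}[\cite{Ven}]\label{average}
Let $\eta\in\cH$ and $h\in H^*(\hat D_H)$. If $\int_{\hat D_H}\eta^\circ h\ne0$, then $\int_H(g\eta)|_H\,h\neq0$ for some $g\in G(\Q)$.
\end{lemma}
\begin{proof}
By semisimplicity, $\eta^\circ$ is a linear combination of the classes $g\eta$.
\end{proof}

\subsection{Special types}
For $\SU(p,q)$ we have $\p^+=V_+\otimes V_-^*$, which we view as the space of $p\times q$ matrices. By \cite{VZ}, each irreducible unitary representation with cohomology is a module $A_{\mathfrak q}$ defined by real numbers $(t_1,\dots,t_p;t'_1,\dots,t'_q)$. Its cohomology lies in the bidegrees $(R^++i,R^-+i)$ with $i\ge0$, where
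\[R^+=\#\{(i,j): t_i>t'_j\},\qquad R^-=\#\{(i,j):t_i<t'_j\}.\]
We call it \emph{special} if the $t'_j$ can be taken all equal. This is automatic when $q=1$. If then $a$ of the $t_i$ are larger and $b$ are smaller than this common value, we denote the module by $A(a,b)$. It has $(R^+,R^-)=(aq,bq)$, and its cohomology is that of $\Gr(q,p+q-a-b)$ with a shift of degree.

\begin{lemma}\label{types}
If $A_{\mathfrak q}$ is not special, then $R^++R^-\ge p$ and $\max(R^+,R^-)\ge p-p/q$.
\end{lemma}
\begin{proof}
Choose a real number $t$, distinct from all $t_i$ and $t'_j$, such that exactly $s$ of the $t'_j$ are smaller than $t$, with $0<s<q$. A row with $t_i>t$ contributes at least $s$ to $R^+$. A row with $t_i<t$ contributes at least $q-s$ to $R^-$. Hence $p\le R^+/s+R^-/(q-s)$. Both claims follow, since $1/s+1/(q-s)\le q/(q-1)$.
\end{proof}

Let
\[S^{a,b}=\big(\wedge^{aq}(\p^+)^*\big)^{\SL_q}\otimes\big(\wedge^{bq}(\p^-)^*\big)^{\SL_q}.\]
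By Cauchy's formula, each of the two factors is irreducible under $K$ when $a,b\le p$. An element of $S^{a,b}$ has bidegree exactly $(a,b)$ in the entries of each column. The invariant form representing $e$ is a multiple of $\det(\sum_i\xi'_{ij}\wedge\xi''_{ij'})_{j,j'}$, where $\xi'_{ij}$ and $\xi''_{ij}$ are the coordinates on $\p^+$ and $\p^-$. It lies in $S^{1,1}$. By Schur's lemma,
\begin{equation}\label{invariant}
(S^{m,m})^K=\C e^m\qquad(m\le p).
\end{equation}
The cohomology of $A(a,b)$ in its lowest degree is carried by the $K$-type generated by the wedge of the first $a$ rows of $\p^+$ and the last $b$ rows of $\p^-$. The corresponding harmonic forms therefore take values in $S^{a,b}$.

Now suppose that the noncompact factors of $G(\R)$ are $\SU(p_v,q_v)$ for $v\in\Sigma$. A \emph{type} is a family $\mathbf t=(a_v,b_v)_{v\in\Sigma}$ with $m_v=a_v+b_v\le p_v$. Put $e^{\mathbf t}=\prod e_v^{m_v}$. Let $\cH[\mathbf t]$ be the contribution of $\bigotimes A(a_v,b_v)$ to Matsushima's formula, and let $P^{\mathbf t}$ be its part of lowest degree $\sum q_vm_v$. If $\cH[\mathbf t]\ne0$ and one $m_v$ vanishes, then all of them vanish by strong approximation, and $\cH[\mathbf t]=\cT$.

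\begin{proposition}\label{product}
\begin{enumerate}
\item If $\eta\in\cH[\mathbf t]$ and $\eta'\in\cH[\mathbf t']$ with $\mathbf t\ne\mathbf t'$, then $(\eta\bar\eta')^\circ=0$.
\item For $\xi,\xi'\in P^{\mathbf t}$ we have $(\xi\bar\xi')^\circ=\langle\xi,\xi'\rangle e^{\mathbf t}$, where $\langle\,,\rangle$ is a nonzero multiple of the $L^2$ inner product.
\item $\cH[\mathbf t]=\cT\cdot P^{\mathbf t}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), the coefficients of the two harmonic forms lie in orthogonal subspaces of $L^2(\Gamma\backslash G(\R))$.

In (2), the mean value of $\xi\wedge\bar\xi'$ lies in $\bigotimes(S^{m_v,m_v})^{K}$. It is a multiple of $e^{\mathbf t}$ by \eqref{invariant}. The Lefschetz operators preserve $\cH[\mathbf t]$, so $P^{\mathbf t}$ is primitive. Multiplying by a power of the K\"ahler class and applying the Hodge--Riemann relations identifies the coefficient.

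For (3), take $0\ne\xi\in P^{\mathbf t}$ in the cohomology of a single copy of $\bigotimes A(a_v,b_v)$. By (2), $f\xi=0$ implies $fe^{\mathbf t}=0$ for $f\in\cT$. Thus
\[\dim\cT\xi\ \ge\ \dim\cT e^{\mathbf t}=\prod_v\binom{p_v+q_v-m_v}{q_v}.\]
The right side is the dimension of the whole cohomology of that copy.
\end{proof}

\section{Theta forms}\label{secTheta}
In this section and the next, $V$ is standard of signature $(p,q)$ with $p,q\ge1$, and $G=\mathrm{Res}_{F/\Q}\SU(V)$. We define the spaces $\Theta(b)$ and show that their products detect the classes of special type.

We also need the Shimura varieties $S_{K_f}=\U(V)(F)\backslash D\times\U(V)(\A_{F,f})/K_f$. Every $X$ has a finite cover which is a connected component of some $S_{K_f}$. Let $\tilde\cH$ be the limit of their cohomology, and let $\tilde P^{a,b}\subset\tilde\cH$ be defined like $P^{a,b}$. Here $A(a,b)$ is extended to $\U(p,q)$ with trivial central character. Restriction to the identity component is a surjection $\tilde\cH\to\cH$ which respects types.

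\subsection{The Weil representation}
Fix a totally imaginary $\delta\in E^\times$ and a nontrivial character $\psi$ of $\A_F/F$. For a Hermitian space $W$ of dimension $m$, the form $\mathrm{tr}_{E/F}(\delta\,(\,,)_V\otimes(\,,)_W)$ on $V\otimes_EW$ is symplectic. Let $\omega_W=\omega_{W,\infty}\otimes\omega_{W,f}$ be its Weil representation and $\theta$ the theta distribution. A unitary Hecke character $\chi$ of $E$, restricting on $\A_F^\times$ to the $m$-th power of the quadratic character of $E/F$, defines an action $\omega_{W,\chi}$ of $\U(V)(\A_F)$ \cite{Kudla}. The action of $G(\A)$ does not depend on $\chi$. We fix in the same way an action of $\U(W)(\A_F)$.

Let $v$ be a real place. Write $V_v=V_+\oplus V_-$, let $(r,s)=(r_v,s_v)$ be the signature of $W_v$, and let $\chi_v(z)=(z/|z|)^{2\kappa}$. We choose conventions so that the Fock model at $v$ is, as a representation of $\U(V_+)\times\U(V_-)$,
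\begin{equation}\label{fock}
\begin{split}
\cP_v={}&\Big(\Sym(V_+^{\oplus r}\oplus V_+^{*\oplus s})\otimes{\det}^{\kappa+\frac{r-s}2}\Big)\\
&\boxtimes\Big(\Sym(V_-^{*\oplus r}\oplus V_-^{\oplus s})\otimes{\det}^{\kappa-\frac{r-s}2}\Big).
\end{split}
\end{equation}
We call $\chi$ \emph{adapted} to $W$ if $\kappa_v=(s_v-r_v)/2$ for every $v$.

Let $W=\langle b\rangle$, with $b$ positive at $v_1$. Anderson's cocycle (\cite{An}; see also \cite{BMM,Shi}) is
\begin{equation}\label{cocycle}
\varphi_b=\bigwedge_{j=1}^q\Big(\sum_{i=1}^pu_i\,\xi'_{ij}\Big),
\end{equation}
where $u_1,\dots,u_p$ is the basis of $V_+\subset\cP_{v_1}$, and we take the vacuum vector at the other real places. For $\phi\in\omega_{W,f}$, the series $\theta(\varphi_b\otimes\phi)$ is a holomorphic $q$-form on $D$, invariant under a congruence subgroup. Let $\Theta(b)=\Theta^V(b)$ be the space of these forms. It is nonzero, $G(\Q)$-stable and independent of the base point of $D$. Complex conjugation gives $\varphi_{-b}$ and $\Theta(-b)=\overline{\Theta(b)}$.

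\begin{lemma}\label{functorial}
\begin{enumerate}
\item If $\tau$ is a similitude of $V$ with multiplier $c\gg0$, then $\tau^*\Theta(b)=\Theta(cb)$. In particular $\Theta(bN(y))=\Theta(b)$ for $y\in E^\times$.
\item Let $V=V_0\oplus V_1\oplus\dots\oplus V_t$ be an orthogonal sum, with $V_0$ totally positive and the other $V_i$ standard. Then $\Theta^V(b)$ restricts onto $\Theta^{V_1}(b)\boxtimes\dots\boxtimes\Theta^{V_t}(b)$ on $\prod D(V_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\tau$ is an isometry $V\otimes\langle cb\rangle\to V\otimes\langle b\rangle$ defined over $F$. It identifies the two Weil representations and their theta distributions. It normalizes $G$, and it carries the cocycle at a point $z\in D$ to a multiple of the cocycle at $\tau z$. For the last claim take $\tau=y$, which acts trivially on $D$.

(2) The Weil representation and the theta distribution are the tensor products of those of the $V_i$. By \eqref{cocycle}, the cocycle restricts to the wedge of the cocycles of $V_1,\dots,V_t$, tensored with the vacuum vector of $V_0$. The theta series of $V_0$ contributes a constant, which is nonzero for suitable finite data.
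\end{proof}

For $W=\langle b_1,\dots,b_m\rangle$ put $\varphi_W=\varphi_{b_1}\wedge\dots\wedge\varphi_{b_m}$. Let $\Theta(W)\subset\cH^{mq}$ be the space of classes of the forms $\theta(\varphi_W\otimes\phi)$. It is the span of the cup products $\Theta(b_1)\cdots\Theta(b_m)$. If $\chi$ is adapted, the same formula defines a $\U(V)(\A_{F,f})$-submodule $\tilde\Theta(W,\chi)\subset\tilde\cH$ which restricts to $\Theta(W)$.

\begin{lemma}\label{independence}
The spaces $\tilde\Theta(W,\chi)$ and $\Theta(W)$ contain the class of $\theta(\omega(h)\varphi_W\otimes\phi)$ for every $h\in\U(W)(F\otimes\R)$. They depend on $W$ only through its isometry class.
\end{lemma}
\begin{proof}
The class varies continuously with $h$ in the cohomology at the level of $\phi$, which is finite dimensional. For $h\in\U(W)(F)$ the form equals $\theta(\varphi_W\otimes\omega(h_f)^{-1}\phi)$. Such $h$ are dense, which proves the first claim. Two decompositions of $W$ into orthogonal lines differ, up to order at each place, by an element of $\U(W)(F\otimes\R)$. This gives the second claim.
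\end{proof}

\subsection{Theta forms detect the special types}
Call an irreducible subspace $\pi\subset L^2(\U(V)(F)\backslash\U(V)(\A_F))$ \emph{of type $(a,b)$} if $\pi_{v_1}=A(a,b)$ and $\pi$ is trivial at the other real places. We use the following result.

\begin{theorem}[Bergeron--Millson--Moeglin]\label{bmm}
Let $\pi$ be of type $(a,b)$, with $0<3(a+b)+|a-b|<2n$. Then there are $W$ and $\chi$, with $\dim W\le a+b$, such that $\pi$ is not orthogonal to the theta functions of $\omega_{W,\chi}$.
\end{theorem}

Indeed, by \cite[Proposition 13.4]{BMM} a character twist of the partial standard $L$-function of $\pi$ has a pole at some $s_0\geq(n+1-a-b)/2$. Such a pole gives a nonzero theta lift to a space of dimension $n+1-2s_0$; see \cite[Part 3]{BMM}, \cite[Theorem B.4]{Liu} or \cite{Wu}. We assume nothing about the signatures of $W$.

\begin{proposition}\label{surjective}
Let $\pi$ be of type $(a,b)$, with $m=a+b\ge1$ and $p\ge m+\max(a,b)$. Then there are a space $W$ of signature $(a,b)$ at $v_1$ and an adapted $\chi$ such that $\tilde\Theta(W,\chi)$ has nonzero projection to $H^{mq}(\g,K;\pi)$. In particular $\pi_f$ is a quotient of $\omega_{W,\chi,f}$.
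\end{proposition}
\begin{proof}
Theorem \ref{bmm} applies. Let $\Pi:\omega_{W,\chi}\to\pi$ be the resulting nonzero map. By continuity it is nonzero on $\bigotimes\cP_v\otimes\omega_{W,f}$. So $\cP_v$ contains the trivial representation for $v\ne v_1$, and $\cP_{v_1}$ contains the lowest $K$-type of $A(a,b)$,
\[\mu=(\underbrace{q,\dots,q}_a,0,\dots,0,\underbrace{-q,\dots,-q}_b)\boxtimes{\det}^{\,b-a}.\]
By \eqref{fock}, the entries in positions $r+1,\dots,\dim V_+-s$ of the highest weight of any $\U(V_+)$-type in $\cP_v$ all equal $\kappa+(r-s)/2$. Since $r+s\le m<n$, this number is zero for $v\neq v_1$.

At $v_1$ we obtain a constant string of entries of $\mu$, of length $p-r-s\ge\max(a,b)$. Suppose its value is $q$. Then $r=0$ and $a\ge b$. By \eqref{fock}, all weights of $\U(V_-)$ then have entries at least $q+s>0$, which contradicts $b-a\le0$. The value $-q$ is excluded symmetrically. So the value is $0$. Hence $\chi$ is adapted, $r\ge a$ and $s\ge b$. Therefore $(r,s)=(a,b)$.

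By Howe \cite[\S3]{Howe}, each $\U(V_+)\times\U(V_-)$-isotypic subspace of $\cP_v$ is generated under the Lie algebra of $\U(W_v)$ by its harmonic polynomials. By \cite{KV}, the harmonics of type $\mu$ form a single copy of $\mu$, because the dual representation is a character. Its highest weight vector is $\Delta^q\Delta'^q$. Here $\Delta$ is the $a\times a$ minor of the first $a$ rows of $V_+^{\oplus a}$, and $\Delta'$ is the $b\times b$ minor of the last $b$ rows of $V_+^{*\oplus b}$. By \eqref{cocycle}, this vector is a nonzero multiple of the value of $\varphi_W$ on the wedge of the corresponding rows of $\p^\pm$. For $v\ne v_1$, the invariant harmonics are the multiples of the vacuum vector.

It follows that $\Pi\circ(\omega(h)\varphi_W\otimes\phi)\neq0$ for some $h$ and $\phi$. The relative Lie algebra complex of $\pi$ has zero differential, so this cochain has nonzero class. We conclude by Lemma \ref{independence}.
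\end{proof}

The proposition holds for every irreducible subspace $\pi$. So the projection of $\sum\tilde\Theta(W,\chi)$ to $\tilde P^{a,b}$ is a submodule with zero orthogonal complement, and hence is all of $\tilde P^{a,b}$.

\begin{corollary}\label{balls}
If $q=1$ and $2m<n$, then $\cH^m$ lies in the ring generated by $\cH^1$ and $\cT$.
\end{corollary}
\begin{proof}
We have $\cH^m=e\,\cH^{m-2}\oplus\bigoplus_{a+b=m}P^{a,b}$. Modulo $e\,\cH^{m-2}$, each $P^{a,b}$ is spanned by products of one-forms. Now use induction on $m$.
\end{proof}

\subsection{Galois conjugation}\label{secGalois}
Assume here that $p\ge q\ge2$ and $k<p-p/q$. Let $\mathfrak S$ be the set of irreducible representations $\pi_f$ such that ${}^\sigma\pi_f$ occurs in $\tilde\cH^{k,k}$ for every $\sigma\in\mathrm{Aut}(\C)$. Let $\cB\subset\tilde\cH^{k,k}$ be the sum of the corresponding isotypic components. The Hodge classes span a submodule of $\tilde\cH^{k,k}$ defined over $\Q$, so they lie in $\cB$.

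Call $W$ \emph{balanced} if $r_v=s_v$ for all real $v$. By Landherr's classification, a balanced space of dimension $2a\geq 2$ has the form
\begin{equation}\label{normalform}
W\cong\langle1,-1\rangle^{\oplus(a-1)}\oplus\langle1,-c\rangle,\qquad c\gg0 .
\end{equation}
Let $P^{a,a}_{\rm bal}\subset P^{a,a}$ be the sum of the projections of the spaces $\Theta(W)$ for these $W$.

\begin{lemma}\label{balanced}
The image of $\cB$ in $\cH$ lies in $\cT\oplus\bigoplus_{1\le a\le k/q}\cT\cdot P^{a,a}_{\rm bal}$.
\end{lemma}
\begin{proof}
By Lemma \ref{types}, only the types $(a,a)$ with $aq\le k$ occur in $\tilde\cH^{k,k}$. They satisfy $a<p(q-1)/q^2\le p/4$, so Proposition \ref{surjective} applies to them. Let $\pi$ be of type $(a,a)$, with $1\le a\le k/q$ and $\pi_f\in\mathfrak S$. By Proposition \ref{product}(3) and the argument preceding Corollary \ref{balls}, it suffices to show that the space $W$ attached to $\pi$ is balanced. As $\chi$ is adapted, this means that $\chi_\infty=1$.

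Since $\dim W$ is even, $\chi$ is an algebraic Hecke character of weight $0$. Let $w$ be a finite place of $E$ that is split over $F$ and at which all data are unramified. The local Weil representation is the space of Schwartz functions on $n\times2a$ matrices, with the linear action of $\mathrm{GL}_n(E_w)$ twisted by $\chi_w(\det)|\det|^{-a}$. By \cite{Min}, the Satake parameter of any irreducible unramified quotient contains the string
\[\chi_w|\cdot|^{\frac{n-2a+1}2-i},\qquad1\le i\le n-2a .\]
Let $\sigma\in\mathrm{Aut}(\C)$. Conjugating this model, we see that the parameter of ${}^\sigma\pi_w$ contains the same string for the unitary Hecke character ${}^\sigma\chi$.

On the other hand, ${}^\sigma\pi_f$ is the finite part of a representation of some type $(a',a')$ with $a'q\le k$. Here $a'\ge1$, since $\pi_f$ is infinite dimensional. So the parameter also contains a string of length $n-2a'$ for a unitary Hecke character $\chi'$ with $\chi'_{v_1}=1$. Both strings have length greater than $n/2$, so they meet. The two characters are unitary, so ${}^\sigma\chi_w=\chi'_w$. This holds for a set of $w$ of density one. Hence ${}^\sigma\chi=\chi'$.

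Thus every conjugate of $\chi$ has trivial infinity type at $v_1$. As $\mathrm{Aut}(\C)$ permutes the complex embeddings of $E$ transitively, $\chi_\infty=1$.
\end{proof}

\section{Twisted special cycles}\label{secTwist}
In this section we find subvarieties on which the classes in $\Theta(1)\Theta(-c)$ become algebraic.

\subsection{The split case}
For $W=\langle1,-1\rangle$, the cocycle $\varphi_W$ is the Kudla--Millson form (see \cite{BMM,Shi}). By \cite{KM}, the class of its theta series is a convergent sum of multiples of $e$ and of the special cycles attached to the groups $\SU(x^\perp)$, for $x\in V$ with $(x,x)\gg0$. In particular, \emph{every class in $\Theta(1)\Theta(-1)$ is algebraic}.

\begin{lemma}\label{special}
Let $\beta\in\cH$ and $\zeta\in\Theta(1)\Theta(-1)$ satisfy $\int_G\beta\zeta\ne0$. Then $\int_{\SU(x^\perp)}\beta\neq0$ for some $x$ with $(x,x)\gg0$.
\end{lemma}
\begin{proof}
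Otherwise the above expansion gives $\int_G\beta e\ne0$, that is, $\int_{\Gr(q,n-1)}\beta^\circ\neq0$. Lemma \ref{average} then gives the required $x$.
\end{proof}

\subsection{Fixed loci of similitudes}
\begin{lemma}\label{similitude}
Suppose that $p=2w+\epsilon$ and $q=2u+\epsilon$, with $\epsilon\in\{0,1\}$, and let $c\gg0$. Then $V$ has a self-adjoint $E$-linear endomorphism $\tau$ with $\tau^2=c'\in c\,N(E^\times)$, whose two eigenspaces at $v_1$ have signatures $(w,u+\epsilon)$ and $(w+\epsilon,u)$.
\end{lemma}
\begin{proof}
Write $V$ as an orthogonal sum of planes, of which $w$ are positive, $u$ are negative and $\epsilon$ are indefinite at $v_1$. On a plane whose form is proportional to $\langle1,\beta\rangle$, the matrix
\[\begin{pmatrix}x&\beta\bar y\\ y&-x\end{pmatrix},\qquad x\in F,\ y\in E,\]
is self-adjoint, has trace zero, and has square $x^2+\beta N(y)$. So it suffices to find $c'\in c\,N(E^\times)$ represented by each of these finitely many ternary quadratic forms. Each plane will then contribute one line to each eigenspace, and the two lines will be orthogonal.

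Write $E=F(\sqrt\Delta)$. The forms represent every positive number at a real place. They are isotropic, hence universal, at all finite places outside a finite set $S$. At $v\in S$ they represent $c'$ whenever $c'\Delta$ is not a square, since an anisotropic quaternary form over $F_v$ has square determinant. The local norms have index at most $2$ in $F_v^\times$, and the squares have index at least $4$. By weak approximation we can therefore choose $c'$ such that $c'\Delta$ is a nonsquare at all $v\in S$. The Hasse--Minkowski theorem finishes the proof.
\end{proof}

The map $\tau$ is a similitude with multiplier $c'$. Let $H_\tau$ be the derived group of its centralizer. It is a Hermitian subgroup, whose domain $D_\tau\subset D$ is the product of the domains of the two eigenspaces. Thus
\[\hat D_\tau=\Gr(u+\epsilon,\,w+u+\epsilon)\times\Gr(u,\,w+u+\epsilon).\]
We call the image of $D_\tau$ in $X$ a \emph{twisted special cycle}. When $c$ is not a norm, $H_\tau$ is a special unitary group over the totally real field $F(\sqrt{c'})$.

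\begin{proposition}\label{twist}
Every class in $\Theta(1)\Theta(-c)$ has algebraic restriction to $H_\tau$.
\end{proposition}
\begin{proof}
By Lemma \ref{functorial}(1), $\Theta(-c)=\Theta(-c')=\tau^*\Theta(-1)$. Since $\tau$ fixes $D_\tau$ pointwise, $\Theta(-c)$ and $\Theta(-1)$ restrict to the same space of forms on $D_\tau$. So $\Theta(1)\Theta(-c)$ and $\Theta(1)\Theta(-1)$ have the same restriction.
\end{proof}

\begin{proposition}\label{hodge}
For any standard $V$ and any $c\gg0$, the classes in $\Theta(1)\Theta(-c)$ are Hodge. In particular they are algebraic if $q=1$.
\end{proposition}
\begin{proof}
By Lemma \ref{functorial}(2) we may add a totally positive space to $V$. So we assume that $n$ is even and $p$ is large. Let $\vartheta$ be such a class. A polarizable Hodge structure splits functorially into the span of its Hodge classes and a complement. Let $\vartheta'$ be the component of $\vartheta$ in the complement.

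The class $\vartheta'$ has bidegree $(q,q)$ and is orthogonal to $\cT$. So $\vartheta'\in P^{1,1}$ by Lemma \ref{types}. By Proposition \ref{twist}, $(g\vartheta')|_{H_\tau}=0$ for all $g\in G(\Q)$. But $(\vartheta'\bar\vartheta')^\circ=\langle\vartheta',\vartheta'\rangle e^2$, and $e^2$ is nonzero on $\hat D_\tau$ since $w\ge2$. Lemma \ref{average} now gives $\vartheta'=0$. The last claim is the Lefschetz $(1,1)$ theorem.
\end{proof}

The next result is not needed for the main theorems. It explains why new cycles are required.

\begin{proposition}\label{notenough}
Let $p\ge q\ge2$. At sufficiently deep level, the Hodge classes in $H^{2d-2q}(X)$ are not spanned by the generalized special cycles of \cite{Shi} capped with their tautological classes.
\end{proposition}
\begin{proof}
Choose $c\gg0$ which is not a norm, and nonzero forms $\omega\in\Theta(1)$ and $\omega'\in\Theta(c)$. By \eqref{invariant} and positivity, $(\omega\bar\omega)^\circ$ and $(\omega'\bar\omega')^\circ$ are nonzero multiples of $e$. Since $e^2\ne0$, averaging shows that $\vartheta=\omega\cdot g\bar\omega'$ is nonzero for some $g$. It is a Hodge class by Proposition \ref{hodge}. So it suffices to show that $\vartheta$ is orthogonal to the cycles in question.

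Such a cycle is a quotient of $z'\times D(U^\perp)$, for a subspace $U\subset V$ and a point $z'\in D(U)$. If $U$ is not positive at $v_1$, the tangent space misses a column, and \eqref{cocycle} restricts to zero. Otherwise we may replace $V$ by $U^\perp$, which has dimension at least $3$ unless the cycle is a point. We must show that $\Theta(1)\Theta(-c)$ has zero projection to $\cT$. If not, the modules $\Theta(1)$ and $\Theta(c)$ share an irreducible constituent.

Let $v$ be a finite place at which $c$ is not a norm, and consider the group of transvections along an isotropic vector of $V_v$. In the mixed model, the nontrivial characters of this group that occur in $\omega_{\langle b\rangle,v}$ form the coset $bN(E_v^\times)$, for a parametrization independent of $b$. So this group, and hence $\SU(V)(F_v)$, acts trivially on the common constituent. By strong approximation the constituent is tautological. This is impossible in bidegree $(q,0)$.
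\end{proof}

\part{Proof of the main theorems}

\section{Standard Hermitian spaces}\label{secA}
In this section $V$ is standard, $p\ge q\ge2$ and $k<p-p/q$. We first choose the shape of the subvariety on which a given class will be tested.

\subsection{A combinatorial lemma}
Let $a\ge1$, and let $\lambda_1\ge\dots\ge\lambda_q\ge0$ have sum $j=k-aq$. Put $d_i=\lambda_i+a+1$, and let $\epsilon_t\in\{0,1\}$ be the parity of $q-t$. Define
\[N_q=\sum_{i\le q}d_i=k+q,\qquad N_t=\sum_{i\le t}d_i+2d_{t+1}+\epsilon_t\quad(0\le t\le q-2).\]
These count the positive directions of $V$ used by $t$ ball quotients and, if $t<q$, one twisted special cycle.

\begin{lemma}\label{count}
There is $t\in\{0,\dots,q-2,q\}$ with $N_t\le p-a+1$.
\end{lemma}
\begin{proof}
Let $\nu=\lfloor(a+j)/(q-1)\rfloor$. Then
\begin{equation}\label{upper}
j\le(q-1)\nu+q-3 .
\end{equation}
Since $p>kq/(q-1)=k+a+(a+j)/(q-1)$, we have $p-a+1\ge k+\nu+2$. Suppose that all the $N_t$ are at least $k+\nu+3$. From $N_q$ we get $\nu\le q-3$.

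Put $T_t=\sum_{i>t}\lambda_i$. For $t\le q-2$,
\[N_t=j+T_t-2T_{t+1}+(t+2)(a+1)+\epsilon_t\le k+T_t-2T_{t+1}+2t+5-q .\]
Hence $T_t-2T_{t+1}\ge\nu+q-2t-2$. Multiply by $2^t$ and sum over $0\le t<\lfloor q/2\rfloor$. Since $T_0=j$, this gives
\[j\ \ge\ (2^{\lfloor q/2\rfloor}-1)\nu+\sum_{0\le t<\lfloor q/2\rfloor}2^t(q-2t-2).\]
The last sum is at least $q-2$. For $q\ne3,5$ we have $2^{\lfloor q/2\rfloor}\ge q$, which contradicts \eqref{upper}. For $q=3$ we have $\nu=0$, and we obtain $1\le j\le0$. For $q=5$ we obtain $3\nu+5\le j\le4\nu+2$, which contradicts $\nu\le2$.
\end{proof}

\subsection{Detecting classes by cycles}
Recall the space $\cB$ of Section \ref{secGalois}.

\begin{proposition}\label{detect}
Every nonzero class in $\cB$ has a nonzero integral over some algebraic cycle of dimension $k$.
\end{proposition}
\begin{proof}
We may apply Hecke translations and pass to finite covers. So we assume that the class has nonzero image $\alpha\in\cH$. If $\alpha^\circ\neq0$, then $\alpha$ pairs nontrivially with a tautological class. Assume $\alpha^\circ=0$.

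\emph{Step 1: a theta class.} Let $a\ge1$ be the smallest index for which $\alpha$ has a nonzero component of type $(a,a)$. By Lemma \ref{balanced} this component is $\sum f_l\xi_l$. Here the $f_l\in\cT$ are linearly independent, and the $\xi_l\in P^{a,a}_{\rm bal}$ are nonzero. There are a balanced $W$ of dimension $2a$ and a class $\eta\in\Theta(W)$ whose component in $P^{a,a}$ is not orthogonal to $\xi_1$. The other components of $\eta$ have types $(a',a')$ with $a'<a$, by Lemma \ref{types}.

Apply \eqref{normalform} and Lemma \ref{independence} to $-W$. By linearity we may take
\[\bar\eta=\zeta_1\cdots\zeta_{a-1}\vartheta,\qquad\zeta_i\in\Theta(1)\Theta(-1),\quad\vartheta\in\Theta(1)\Theta(-c),\quad c\gg0.\]
By Proposition \ref{product} and the minimality of $a$,
\[(\alpha\,\zeta_1\cdots\zeta_{a-1}\vartheta)^\circ=f\,e^{2a},\]
where $f$ is a nonzero symmetric polynomial in $x_1,\dots,x_q$ of degree $j=k-aq$.

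\emph{Step 2: Schubert calculus.} Let $x_1^{\lambda_1}\cdots x_q^{\lambda_q}$ be the lexicographically leading monomial of $f$, and take $t$ from Lemma \ref{count}. If $t<q$, write $q-t=2u+\epsilon$ with $\epsilon=\epsilon_t$, and put $w=d_{t+1}$. Let
\[\hat Y=\prod_{i\le t}\mathbb P^{d_i}\times\Gr(u+\epsilon,\,w+u+\epsilon)\times\Gr(u,\,w+u+\epsilon),\]
where the Grassmannians are omitted if $t=q$. Since $N_t\le p-a+1$, direct sum embeds $\hat Y$ in $\Gr(q,n-a+1)$.

We claim that $fe^{a+1}$ is nonzero on $\hat Y$. Integrating it over the projective spaces gives $f'\cdot(x_{t+1}\cdots x_q)^{a+1}$, where $f'\neq0$ is the coefficient of $x_1^{\lambda_1}\cdots x_t^{\lambda_t}$ in $f$. This proves the claim if $t=q$. Otherwise $f'$ is symmetric, of degree at most $\lambda_{t+1}$ in each variable. So it is a combination of products $s_\mu\otimes s_{\mu'}$ of Schur polynomials in the two groups of Chern roots, with $\mu_1,\mu'_1\le\lambda_{t+1}$. After multiplication by $(x_{t+1}\cdots x_q)^{a+1}$, the first rows have length at most $w$. These classes are linearly independent on the product of the two Grassmannians. The claim follows.

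Choose a homogeneous $h\in H^*(\hat Y)$ with $\int_{\hat Y}fe^{a+1}h\ne0$. Choose $y\in\cT$ whose restriction to $\Gr(q,n-a+1)$ is the pushforward of $h$. Then
\[\int_G\alpha\,\zeta_1\cdots\zeta_{a-1}\vartheta\,y=\int_{\Gr(q,n)}fe^{2a}y=\int_{\hat Y}fe^{a+1}h\ne0 .\]

\emph{Step 3: passage to a special cycle.} Apply Lemma \ref{special} a total of $a-1$ times, using Lemma \ref{functorial}(2) to restrict the remaining $\zeta_i$. We obtain a standard subspace $V'\subset V$ of signature $(p-a+1,q)$ such that $\int_{G'}\alpha\vartheta y\neq0$, where $G'=\SU(V')$. By the choice of $y$, this says that
\begin{equation}\label{nonzero}
\int_{\hat Y}\big((\alpha\vartheta)|_{G'}\big)^\circ\,h\ne0 .
\end{equation}

\emph{Step 4: the cycle.} Group the vectors of an orthogonal basis of $V'$ so that
\[V'=V_0\oplus V_1\oplus\dots\oplus V_t\oplus V''.\]
Here $V_0$ is totally positive, $V_i$ has signature $(d_i,1)$, and $V''$ has signature $(2w+\epsilon,2u+\epsilon)$, or is zero if $t=q$. Apply Lemma \ref{similitude} to $V''$ and $c$, and put
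\[H=\SU(V_1)\times\dots\times\SU(V_t)\times H_\tau\subset G' .\]
Its compact dual is $\hat Y$. By \eqref{nonzero} and Lemma \ref{average}, there is $g\in G'(\Q)$ with
\[\int_H(g\alpha)|_H\cdot(g\vartheta)|_H\cdot h\neq0 .\]
By Lemma \ref{functorial}(2), $(g\vartheta)|_H$ is a sum of external products of classes coming from $\Theta(1)\Theta(-c)$ for the spaces $V_i$ and $V''$. These are algebraic on the ball quotients by Proposition \ref{hodge}, and on the twisted cycle by Proposition \ref{twist}. Hence $(g\vartheta)|_H\cdot h$ is a combination of algebraic cycles of dimension $k$. Its pushforward under $z\mapsto g^{-1}z$ pairs nontrivially with $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA} and Corollary \ref{corA}}
It suffices to treat $S=S_{K_f}$. Let $z$ be the dimension of the space of algebraic classes in $H^{2d-2k}(S)$. By Proposition \ref{detect}, $\dim\cB^{K_f}\le z$. The Hodge classes of degree $2k$ lie in $\cB^{K_f}$. By hard Lefschetz, those of degree $2d-2k$ therefore span a space of dimension at most $z$. So they are algebraic.

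For Tate classes we use the Hodge--Tate decomposition, as in \cite{BMM}. The variety $S$ and its Hecke correspondences are defined over a number field $E_1\subset\C$. Enlarge $E_1$ so that its Galois group fixes the space $T$ of Tate classes of degree $2k$. An isomorphism $\iota:\overline\Q_\ell\to\C$ determines an $\ell$-adic place of $E_1$. Faltings' theorem \cite{Fal} at that place gives a Hecke equivariant injection $T\otimes_\iota\C\to H^{k,k}(S)$. Replacing $\iota$ by $\sigma\iota$ shows that all constituents of $T\otimes_\iota\C$ belong to $\mathfrak S$. So $\dim T\le\dim\cB^{K_f}\le z$, and hard Lefschetz again concludes the proof.

For the corollary, let $L$ be an ample class and $\alpha$ a Hodge class of degree $2k$. Then $L^{d-2k}\alpha$ is algebraic, so $\alpha$ is motivated. A numerically trivial cycle of codimension $k$ is orthogonal to all Hodge classes of degree $2d-2k$, so its class vanishes. \qed

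\section{Arbitrary signatures and other classical groups}\label{secB}
In this section we prove Theorem \ref{thmB}. We need one more known result.

\begin{theorem}[{\cite[Theorem 1.1]{Liu}}]\label{liu}
If $V$ is standard of signature $(n-1,1)$ with $n\ge3$, the Albanese variety of every congruence quotient of $D$ is a CM abelian variety.
\end{theorem}

\subsection{Proof of Theorem \ref{thmB}(1)}\label{secB1}
We may assume that $k\ge1$ and that $D$ is not a point. Then $n\ge3$. Being anisotropic, $V$ is definite at some real place, so $F\ne\Q$. After rescaling the form, the signatures $(p_v,q_v)$ satisfy $p_v\ge q_v$. Thus $p_v\geq n/2>k$.

Let $0\neq\alpha\in H^k(X)$. It suffices to pair $\alpha$ nontrivially with a class in the image of an algebraic correspondence from a CM abelian variety. This is clear if $\alpha$ is tautological. Otherwise, by Lemma \ref{types}, $\alpha$ has a nonzero component of some type $\mathbf t$ with all $m_v\ge1$. Write this component as $\sum f_l\xi_l$ with orthogonal $\xi_l\in P^{\mathbf t}$. By Proposition \ref{product} we obtain $\xi\in P^{\mathbf t}$ with
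\[(\alpha\bar\xi)^\circ=f\,e^{\mathbf t},\]
where $f$ is a nonzero homogeneous polynomial in the Chern roots.

There are $Q=\sum q_v$ Chern roots $x_1,\dots,x_Q$. Let $v(i)$ be the place of $x_i$, and put $m_i=m_{v(i)}$. Choose a monomial $\prod x_i^{\lambda_i}$ of $f$, and put $d_i=m_i+\lambda_i$. Then $\sum(m_i+2\lambda_i)=k$. In particular $\sum d_i\le k$, and $m_i+Q-1\le k$ for each $i$. Hence
\begin{equation}\label{spare}
n-\sum_{l}(d_l+1)\ \ge\ 2k+1-k-Q\ \ge\ m_i\qquad\text{for each }i .
\end{equation}

By weak approximation, $V$ has an orthogonal basis in which each vector is negative at no more than one place. Group its vectors to write $V=V_0\oplus V_1\oplus\dots\oplus V_Q$. Here $V_0$ is totally positive, and $V_i$ has signature $(d_i,1)$ at $v(i)$ and is positive elsewhere. Let $H=\prod\SU(V_i)$. Then $\hat D_H=\prod\mathbb P^{d_i}$, and $\int_{\hat D_H}fe^{\mathbf t}$ is the chosen coefficient of $f$. By Lemma \ref{average}, there is $g\in G(\Q)$ with
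\begin{equation}\label{pairB}
\int_H(g\alpha)|_H\cdot\beta\ne0,\qquad\beta=(g\bar\xi)|_H .
\end{equation}

The form $g\bar\xi$ has degree $m_v$ in each column at $v$, and each factor of $D_H$ is tangent to a single column. Hence $\beta\in\bigotimes_i\cH^{m_i}(\SU(V_i))$. The same holds if, for one index $i$, we replace $V_i$ by $V_i\oplus V_0$. Let $M_i$ be the image of the restriction map
\[\cH^{m_i}(\SU(V_i\oplus V_0))\to\cH^{m_i}(\SU(V_i)).\]
We conclude that $\beta\in M_i\otimes\bigotimes_{l\ne i}\cH^{m_l}(\SU(V_l))$ for each $i$. Intersecting these subspaces gives $\beta\in\bigotimes_iM_i$.

By \eqref{spare}, $\dim(V_i\oplus V_0)\ge2m_i+1\geq3$. So Corollary \ref{balls} and Theorem \ref{liu} apply to $V_i\oplus V_0$. Let $A$ be the product of the Albanese varieties of these $Q$ ball quotients at a sufficiently deep level. Let $u:Y\to A$ be the induced map from a congruence quotient $Y$ of $D_H$. Then $\beta=\sum h_r\,u^*\beta_r$, with $h_r$ algebraic and $\beta_r\in H^*(A)$. By \eqref{pairB}, $\alpha$ pairs nontrivially with the pushforward to $X$ of some $h_r\,u^*\beta_r$. \qed

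\subsection{Proof of Theorem \ref{thmB}(2)}
By the K\"unneth formula we may assume that $G$ is $\Q$-simple, defined by a form $V$ of rank $r\ge4k+5$ over a division algebra $B$. A form of rank at least $5$ which is isotropic at all real places is isotropic \cite[Chapter 10]{Sch}. Embedding one basis vector at a time, we see that a form of rank at most $r-3$ embeds in $V$ as soon as it does so at the real places. There are three cases.

\emph{The involution is of the second kind.} Then $G(\R)=\prod\SU(p_v,q_v)$, and we may assume $p_v\ge q_v$. Section \ref{secTaut} applies and gives $\xi$, $m_i$ and $d_i$ as in Section \ref{secB1}. After rescaling, we may assume that the involution is positive. A generic symmetric element then generates, over the center, a maximal subfield $E'\subset B$ which is CM and stable under the involution.

Choose Hermitian spaces $V_0,\dots,V_Q$ over $E'$ of total dimension $2k+1$. We take $V_0$ totally positive, and $V_i$ of signature $(d_i,1)$ at one place above $v(i)$ and positive elsewhere. Then $(\bigoplus V_i)\otimes_{E'}B$ has negative index $q_v$ at each $v$, so it embeds in $V$. At the real places the groups $\SU(V_i)$ and $\SU(V_i\oplus V_0)$ are embedded in blocks, as before. The rest of Section \ref{secB1} applies unchanged.

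\emph{$G(\R)$ has a factor isogenous to $\mathrm{Sp}(2r,\R)$ or $\mathrm{SO}^*(2r)$.} This factor has real rank greater than $k$. By the vanishing theorem below the real rank \cite{BW} and strong approximation, $H^k(X)$ is tautological.

\emph{All noncompact factors are $\mathrm{Spin}(N-2,2)$}, with $N=r$ or $2r$. Let $x_v$ be the K\"ahler class of the factor at $v$. In degree at most $2k<N-2$, the ring $\cT$ agrees with the polynomial ring in the $x_v$. Use the Lefschetz decomposition for all factors at once to write $\alpha$ as a sum of terms $\prod x_v^{\lambda_v}\xi$. Here each $\xi$ is primitive and of pure Hodge type in every factor.

Choose a nonzero term which is not tautological, and let $m_v$ be the degree of $\xi$ at $v$. By strong approximation all $m_v\ge1$. By the orthogonality of the Lefschetz decomposition and the Hodge--Riemann relations, the monomial $\prod x_v^{m_v+\lambda_v}$ occurs in $(\alpha\bar\xi)^\circ$.

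Let $E'$ be a CM quadratic extension of the center of $B$, contained in $B$ if $B$ is a quaternion algebra. Take Hermitian spaces $V_0$ and $V_v$ over $E'$ of total dimension $2k+1$ as before, with one $V_v$ for each noncompact place and $d_v=m_v+\lambda_v$. Their sum gives a quadratic form of rank $4k+2$, or a skew Hermitian form of rank $2k+1$ over $B$. After scaling it to have the right signs at the real places, it embeds in $V$. The ball of $V_v$ then maps holomorphically to the factor at $v$, and $x_v$ restricts to its K\"ahler class. We conclude by the last three paragraphs of Section \ref{secB1}. \qed

\subsection{Proof of Corollary \ref{corB}}
Theorem \ref{thmB} gives a surjection $\bigoplus H^{j_i}(A,\Q)(-r_i)\to H^{2d-k}(X,\Q)$ of polarizable Hodge structures. A Hodge substructure of the target lifts to an isomorphic substructure of the source. By \cite{OAI}, its projections to the $H^{j_i}(A,\Q)$ have the geometric coniveau predicted by their Hodge types. Algebraic correspondences respect geometric coniveau, with the appropriate shift \cite{AK}. This proves the generalized Hodge conjecture for $H^{2d-k}(X,\Q)$, which contains the Hodge conjecture when $k$ is even.

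The correspondences may be defined over a number field. Galois acts semisimply on the $\ell$-adic cohomology of $A$, so Tate classes lift to Tate classes. On a CM abelian variety these are spanned by Hodge classes \cite{Poh}, which are algebraic by \cite{OAI}. \qed

\end{document}
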